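\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal{CC}^d}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Singular sets of convex functions]{Singular sets of convex functions and the converse of Alexandrov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which subsets of $\R^d$ can carry the singularities of a convex function. For every Lebesgue null set there is a convex function, belonging to $W^{2,p}_{\rm loc}$ for all $p<\infty$, which is twice differentiable at no point of the set. Our main result is that for $d\ge2$ this converse of Alexandrov's theorem fails at $p=\infty$, and that the critical Hausdorff dimension is $k=\lceil d/2\rceil$. There are sets of dimension arbitrarily close to $k$ which contain a point of twice differentiability of \emph{every} $C^{1,1}$ function, and no set of zero $k$-dimensional measure has this property. We also show that on any set of dimension $s<d$ some convex function has all its pointwise H\"older exponents at most $1+s/d$. This bound is optimal, and on compact sets it is achieved by typical convex functions.
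\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the sets on which a convex function of $d$ variables can be singular. Alexandrov's theorem \cite{Al} and the multifractal analysis carried out by Buczolich and Seuret \cite{BS} show that these sets are small. We study the inverse problem: given a small set, is there a convex function which is singular at each of its points?

We begin with the two notions of regularity involved.

\begin{definition}
Let $f$ be a real function defined near $x\in\R^d$. Its \emph{pointwise H\"older exponent} $h_f(x)$ is the supremum of the numbers $h\ge0$ such that $f(x+z)=P(z)+O(|z|^h)$ as $z\to0$, for some polynomial $P$. The function $f$ is \emph{twice differentiable} at $x$ if $f(x+z)=P(z)+o(|z|^2)$ for some polynomial $P$.
\end{definition}

\begin{definition}
For a convex function $f$, put
$$\Gamma_f(x,r)=\max_{|z|=r}\big(f(x+z)+f(x-z)-2f(x)\big).$$
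The set of points of \emph{infinite upper curvature} of $f$ is
$$E_f^\infty=\Big\{x:\ \limsup_{r\to0}r^{-2}\,\Gamma_f(x,r)=\infty\Big\}.$$
\end{definition}

Clearly $f$ is twice differentiable at no point of $E^\infty_f$. We write $\dim$ for the Hausdorff dimension and $\HH^s$ for the Hausdorff measures. A function is $C^{1,1}$ if its gradient is Lipschitz. The space of continuous convex functions on $[0,1]^d$, with the supremum distance, is denoted by $\CC$, and ``typical'' refers to Baire category in this space.

By Alexandrov's theorem, a convex function is twice differentiable outside a Lebesgue null set. Our first result says that every null set can be exceptional.

\begin{theorem}\label{th1}
A set $E\subset\R^d$ equals $E_f^\infty$ for some convex $f:\R^d\to\R$ if and only if it is a Lebesgue null $G_\delta$ set. In this case $f$ can be chosen in $\bigcap_{p<\infty}W^{2,p}_{\rm loc}$. In particular, for every null set there is such a function which is twice differentiable at none of its points.
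\end{theorem}

On the line the last assertion remains true for $p=\infty$, by Zahorski's theorem \cite{Zah} applied to $f'$. Our main result shows that it is false in every higher dimension, and that the transition takes place at half the dimension of the space.

\begin{theorem}\label{th2}
Let $d\ge2$ and $k=\lceil d/2\rceil$.
\begin{enumerate}
\item[(i)] For every $\tau>0$ there is a $G_\delta$ set $N\subset\R^d$ with $\dim N\le k+\tau$ and with the following property. For every non-empty open set $U$ and every $f\in C^{1,1}(U)$, the map $\nabla f$ is differentiable at some point of $N\cap U$. In particular $f$ is twice differentiable there.
\item[(ii)] If $\HH^k(E)=0$, then some convex $f\in C^{1,1}(\R^d)$ is twice differentiable at no point of $E$.
\end{enumerate}
Hence $\lceil d/2\rceil$ is the infimum of the dimensions of the sets which contain a point of twice differentiability of every convex $C^{1,1}$ function.
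\end{theorem}

The set $N$ is Lebesgue null as soon as $\tau<1$. The nearest point projection onto a closed convex set is a Lipschitz gradient, and so is every proximal map \cite{Mo}. Thus this one null set contains a dense set of points of differentiability of each of these maps. We do not know whether the infimum in Theorem \ref{th2} is attained.

Finally we consider the exponents between $1$ and $2$. It is proved in \cite{BS} that $\dim\{h_f\le h\}\le d-2+h$ for $f\in\CC$ and $1\le h\le2$, with equality for typical $f$. For the inverse problem the threshold is a different one, namely $d(h-1)$.

\begin{theorem}\label{th3}
Let $0<s<d$.
\begin{enumerate}
\item[(i)] If $E\subset\R^d$ and $\dim E\le s$, then there is a convex $f:\R^d\to\R$ with $h_f\le1+s/d$ everywhere on $E$. If $E$ is a compact subset of $(0,1)^d$, the typical $f\in\CC$ has this property.
\item[(ii)] There are a compact set $E\subset(0,1)^d$ with $\dim E=s$ and a probability measure $\mu$ on $E$ such that every $f\in\CC$ satisfies $h_f\ge1+s/d$ at $\mu$-almost every point.
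\end{enumerate}
\end{theorem}

Let us compare these statements with what is known for first derivatives. The sets where a convex function can fail to be differentiable were described by Zaj\'\i\v cek \cite{Zaj}. For Lipschitz functions, Preiss \cite{Pr} discovered null sets in $\R^d$, $d\ge2$, containing a point of differentiability of every real-valued one; such sets can be compact and of dimension one \cite{DM}. The result closest to ours is due to Preiss and Speight \cite{PS}: for $n<d$ there are sets of dimension at most $n+\tau$ containing a point of differentiability of every Lipschitz map $\R^d\to\R^n$. For maps $\R^d\to\R^d$ the situation is the opposite. No null set has this property when $d=2$ \cite{ACP}, and the same was announced for all $d$ by Cs\"ornyei and Jones (see the introduction of \cite{PS}, and \cite{DPR} for the version concerning measures). We know of no earlier result of this kind for second derivatives in dimension $d\geq 2$.

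\begin{remark}
Theorem \ref{th2}(i) does not follow by applying these results to $\nabla f$, which maps $\R^d$ to $\R^d$. It is a consequence of the symmetry of the Hessian. After adding a saddle to $f$, we may assume that $D^2f$ has signature $(k,d-k)$. A quadratic form $A$ of this signature vanishes on a subspace of dimension $d-k$, and therefore $\operatorname{tr}(AD^2f)$ is a divergence in only $k$ variables.

We borrow two ideas from \cite{LPT,PS}: maximizing a penalized square norm of the derivative, in the manner of the variational principle of \cite{BP}, and using singular doubling measures in the transversal directions. Unlike these works, we maximize over Lebesgue points of the full derivative. Transversal increments are then controlled by a self-improving estimate, Lemma \ref{core}, and this keeps the proof short.
\end{remark}

\section{Preliminary results}

\subsection{Basic notation}

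Balls $B(x,r)$ are open, $|E|$ is the Lebesgue measure of $E$, and $\fint$ is an average. For matrices, $\langle X,Y\rangle=\operatorname{tr}(X^TY)$, $|X|$ is the associated norm, and $\|X\|\le|X|$ is the operator norm. The eigenvalues of a symmetric matrix are $\lambda_1\le\dots\le\lambda_d$. Partitions of unity on an open set are always smooth, locally finite, and made of compactly supported functions. Inequalities for the Hessian of a $C^{1,1}$ function are meant almost everywhere.

For a Radon measure $\mu$ and $g\ge0$, let $\MM_\mu g(y)=\sup_{r>0}\fint_{B(y,r)}g\,d\mu$. We write $\MM$ when $\mu$ is the Lebesgue measure. There is $C_0=C_0(d)\ge1$ such that \cite[Theorem 2.19]{Ma}
\begin{equation}\label{weak}
\mu\{\MM_\mu g>t\}\le\frac{C_0}t\int g\,d\mu .
\end{equation}
We also need the local version
\begin{equation}\label{weakloc}
|B(y,2r)\cap\{\MM g>t\}|\le C(d)\,r^d\,\frac{\MM g(y)}{t}.
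\end{equation}
This is trivial if $2^d\MM g(y)>t/2$. Otherwise, the part of $g$ outside $B(y,4r)$ has maximal function at most $2^d\MM g(y)\le t/2$ on $B(y,2r)$, and one applies \eqref{weak} to $g\one_{B(y,4r)}$.

\subsection{Convex functions with a large Laplacian on a small set}

The distributional Laplacian of a convex function $f$ is a positive measure. Put $e_f(x,r)=r^{1-d}\Delta f(B(x,r))$.

\begin{lemma}\label{means}
Let $f$ be convex, and let all the closed balls below lie in the interior of its domain.
\begin{enumerate}
\item[(a)] The function $r\mapsto e_f(x,r)$ is non-decreasing.
\item[(b)] If $L$ is a supporting affine function at $x$, then $0\le f-L\le C(d)\,r\,e_f(x,2r)$ on $B(x,r)$.
\item[(c)] If $\Delta f\ge d\,b$ on $B(x,r)$, then $\Gamma_f(x,r)\ge br^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(r)$ be the mean of $f-f(x)$ on $\partial B(x,r)$. It is convex and non-decreasing, $m(0)=0$, and by the divergence theorem its left derivative is a dimensional multiple of $e_f(x,r)$. This gives (a), and $m(2r)\le Cr\,e_f(x,2r)$. For $y\in B(x,r)$,
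$$(f-L)(y)\le\fint_{B(y,r)}(f-L)\le2^d\fint_{B(x,2r)}(f-L)\le2^dm(2r),$$
whence (b). In (c) the function $f-\frac b2|\cdot-x|^2$ is subharmonic, so $\Gamma_f(x,r)\ge2m(r)\ge br^2$.
\end{proof}

The next lemma is the familiar first step in the proof of the isoperimetric inequality by mass transport.

\begin{lemma}\label{transport}
If $0\le g\in L^1(\R^d)$, there is a convex $\varphi:\R^d\to\R$ with $\Lip\varphi\le C(d)\|g\|_1^{1/d}$ and $\Delta\varphi\ge d\,g^{1/d}$.
\end{lemma}

\begin{proof}
Assume that $g\neq0$, and let $B$ be the ball centered at $0$ with $|B|=\|g\|_1$. By the Brenier--McCann theorem \cite{Br,Mc1}, there is a convex function $\varphi$ whose gradient pushes $g\,dx$ to the Lebesgue measure on $B$. Replace $\varphi$ by the supremum of its supporting affine functions with slope in $B$. This does not change $\nabla\varphi$ almost everywhere on $\{g>0\}$, and gives the Lipschitz bound. By \cite[Theorem 4.4]{Mc2}, the pointwise Hessian satisfies $\det D^2\varphi=g$ almost everywhere on $\{g>0\}$. Its trace is therefore at least $d\,g^{1/d}$, and this trace is the density of the absolutely continuous part of $\Delta\varphi$.
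\end{proof}

To obtain a bounded Hessian we use the double envelope of Lasry and Lions \cite{LL}, whose gradient is expressed by a proximal map. Proximal maps also appear in G\'asp\'ar's recent solution \cite{Ga} of Laczkovich's problem on Lipschitz images of sets of positive measure.

\begin{lemma}\label{block}
Let $Z\subset\R^k$ be a Lebesgue null set and let $R,\delta>0$. There is $w\in C^{1,1}(\R^k)$ such that $0\le D^2w\le I$, $|w|+|\nabla w|\le\delta$ on $B(0,R)$, and $w$ is smooth with $\Delta w\ge1/2$ on a neighborhood of $Z$.
\end{lemma}

\begin{proof}
Let $G\supset Z$ be an open set of small measure. Lemma \ref{transport}, applied in $\R^k$ to $2^k\one_G$, gives a convex $\varphi$ with $\Lip\varphi\le C|G|^{1/k}$ and $\Delta\varphi\ge2k$ in $G$. Put
$$\psi(p)=\max_z\Big(\varphi(p+z)-\frac{|z|^2}2\Big),\qquad v(x)=\min_p\Big(\psi(p)+\frac{|x-p|^2}2\Big).$$
The function $\psi$ is convex and $\Lip\psi\le\Lip\varphi$. By \cite{Mo}, the minimizer $p(x)$ is the unique $p$ with $x\in p+\partial\psi(p)$, the function $v$ is convex, and $\nabla v(x)=x-p(x)$ is $1$-Lipschitz. So $0\le D^2v\le I$ and $|\nabla v|\le\Lip\varphi$.

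Let $x\in G$ and $p=p(x)$. We claim that the convex set $p+\partial\psi(p)$ is not reduced to $x$. Otherwise $\psi$ is differentiable at $p$, with gradient $x-p$. Let $x'$ maximize $\varphi-\frac12|\cdot-p|^2$. The function $\varphi(x')-\frac12|x'-\cdot|^2$ touches $\psi$ from below at $p$, so $\nabla\psi(p)=x'-p$ and $x'=x$. But $\varphi-\frac12|\cdot-p|^2$ has Laplacian at least $k$ in $G$, so it has no maximum there. This proves the claim. Consequently $p(\cdot)$ is constant on a segment starting at $x$, and $1$ is an eigenvalue of $D^2v(x)$ whenever $\nabla v$ is differentiable at $x$. Thus $\Delta v\ge1$ almost everywhere in $G$.

It remains to smooth $v$ in $G$. Let $\beta>0$, let $(\zeta_j)_{j\ge1}$ be a partition of unity on $G$, and put $u_j=\zeta_j(v_j-v)$. Here $v_j$ is a mollification of $v$, so fine that $\Delta v_j\ge1$ on $\supp\zeta_j$ and
$$|u_j|+|\nabla u_j|+|D^2u_j-\zeta_j(D^2v_j-D^2v)|\le2^{-j}\beta .$$
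The partial sums of $\tilde v=v+\sum_ju_j$ have Hessians between $-\beta I$ and $(1+\beta)I$, hence so does $\tilde v$. In $G$, the function $\tilde v=\sum_j\zeta_jv_j$ is smooth and $\Delta\tilde v\ge1-k\beta$. If $|G|$ and $\beta$ are small enough, we can take
$w=(\tilde v-v(0)+\frac\beta2|x|^2)/(1+2\beta)$.
\end{proof}

We will use Lemma \ref{block} in the following localized form.

\begin{proposition}\label{pert}
Let $1\le k\le d$ and let $E\subset\R^d$ satisfy $\HH^k(E)=0$. Let $(\zeta_j)_{j\ge1}$ be a partition of unity on an open set $\Omega\supset E$, and let each $\Pi_j$ be either $0$ or an orthogonal projection of rank $k$. Let $0<\delta\le1/(4d)$ and let $\ep:\Omega\to(0,\infty)$ be continuous. Then there is $w\in C^{1,1}(\R^d)$, smooth on a neighborhood of $E$, such that:
\begin{enumerate}
\item[(a)] $|w|\le\ep$ in $\Omega$, while $w=0$ and $D^2w=0$ outside $\Omega$;
\item[(b)] $|D^2w-\sum_j\zeta_jT_j|\le\delta$ in $\Omega$, for some matrix fields with $0\le T_j(x)\le\Pi_j$;
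\item[(c)] $\Delta w(x)\ge1/4$ at each $x\in E$ such that $\Pi_j\ne0$ whenever $\zeta_j(x)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\Pi_j=0$, put $w_j=0$. Otherwise $\Pi_j(E)$ is a null set in the range of $\Pi_j$, and we let $w_j$ be the composition of $\Pi_j$ with a function given by Lemma \ref{block} for this set. Then $T_j=D^2w_j$ satisfies $0\le T_j\le\Pi_j$. We can make $w_j$ and $\nabla w_j$ so small on $\supp\zeta_j$ that
$$|\zeta_jw_j|\le2^{-j}\min(1,\ep),\qquad |D^2(\zeta_jw_j)-\zeta_jT_j|\le2^{-j}\delta .$$
The series $w=\sum_j\zeta_jw_j$ converges uniformly. The Hessians of its partial sums are uniformly bounded, vanish outside $\Omega$, and converge almost everywhere. Hence $w\in C^{1,1}$, and (a) and (b) hold. The sum is locally finite in $\Omega$, so $w$ is smooth near $E$. At the points described in (c) we have $\Delta w\ge1/2-d\delta\ge1/4$.
\end{proof}

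\section{First results on prescribed singularities}

\begin{proof}[Proof of Theorem \ref{th1}]
The set $E_f^\infty$ is null by Alexandrov's theorem. It is a $G_\delta$, being the set where the lower semicontinuous function $\sup_{0<r\le1}r^{-2}\Gamma_f(\cdot,r)$ is infinite.

Conversely, let $E=\bigcap_{n\ge1}\Omega_n$, where the open sets $\Omega_n$ decrease and $|\Omega_n|\le2^{-n}$. Let $w_n$ be given by Proposition \ref{pert} for $\Omega=\Omega_n$, $k=d$, all $\Pi_j=I$, $\delta=2^{-n}/(4d)$ and $\ep=2^{-n}\min(1,\dist(\cdot,\R^d\setminus\Omega_n)^2)$. Put
$$f=\frac{|x|^2}2+\sum_{n\ge1}w_n .$$
Since $D^2w_n\ge-2^{-n}I$, the function $f$ is convex, and it remains convex if finitely many $w_n$ are removed. Since $\|D^2w_n\|_{L^p}\le C2^{-n/p}$, it belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$.

If $x\in E$, then $w_1+\dots+w_n$ is smooth near $x$, with Laplacian at least $n/4$ at $x$. So $\liminf_{r\to0}r^{-2}\Gamma_f(x,r)\ge n/(4d)$ for every $n$. If $x\notin\Omega_n$, then $|\sum_{j\ge n}w_j(x+z)|\le|z|^2$ for all $z$, and the other terms are $C^{1,1}$. Hence $E_f^\infty=E$. The last assertion follows because every null set lies in a null $G_\delta$ set.
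\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Put $\theta=s/d$.

(i) For each $n$, cover $E$ by balls $B(x_i,r_i)$ with $r_i\le1/n$ and $\sum_ir_i^{s+1/n}\le2^{-nd}$. Apply Lemma \ref{transport} to $g=\sum_ir_i^{s+1/n-d}\one_{B(x_i,2r_i)}$. We get a convex $\varphi_n$ with $\Lip\varphi_n\le C2^{-n}$, and we may assume that $\varphi_n(0)=0$. Let $\varphi=\sum_n\varphi_n$. By Lemma \ref{means}(c), for every $x\in E$ and every $n$ there is $r\le1/n$ with
\begin{equation}\label{gam}
\Gamma_\varphi(x,r)\ge r^{1+\theta+1/(nd)}.
\end{equation}
If $h_\varphi(x)>1+\theta$, then $\Gamma_\varphi(x,r)=O(r^h)$ for some $h\in(1+\theta,2)$, contrary to \eqref{gam}.

Let now $E\subset(0,1)^d$ be compact. Let $\mathcal G_n$ consist of those $f\in\CC$ such that for each $x\in E$ there is $r<\min(1/n,\dist(x,\partial[0,1]^d))$ with $\Gamma_f(x,r)>r^{1+\theta+1/n}$. This set is open because $E$ is compact. It is dense because, by \eqref{gam}, it contains $f+t\varphi$ for all $f\in\CC$ and $t>0$. Every $f\in\bigcap_n\mathcal G_n$ satisfies $h_f\le1+\theta$ on $E$.

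(ii) Start with the cube $[1/3,2/3]^d$, of side $r_0=1/3$. Divide each cube of generation $n$, of side $r_n$, into equal cells of side $\ell_{n+1}$. At the center of each cell keep a closed cube of side $r_{n+1}=\ell_{n+1}^{1/\theta}$. We choose $\ell_{n+1}$ so small that $\ell_{n+1}\le r_n^n$ and $(\sqrt d+1)r_{n+1}\le\ell_{n+1}$. Let $E$ be the resulting Cantor set, and let $\mu$ give equal masses to the cubes of each generation. There are at most $\ell_n^{-d}=r_n^{-s}$ cubes of generation $n$, so $\dim E\le s$.

For $f\in\CC$, the function $I(r)=\int e_f(x,r)\,d\mu(x)$ is finite and non-decreasing on $(0,1/4]$. Let $n$ be large and $\ell_{n+1}\le r\le r_n$. Let $R$ be a cube of generation $n$ and $R^+$ its open $r_n$-neighborhood. Since $\mu(R\cap B(y,r))\le C(r/r_n)^d\mu(R)$ for all $y$, Fubini's theorem gives
$$\int_Re_f(x,r)\,d\mu\le C\,r\,r_n^{-d}\,\Delta f(R^+)\,\mu(R).$$
By Lemma \ref{means}(a), for every $x\in R$,
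$$r_n^{1-d}\Delta f(R^+)\le Ce_f(x,(\sqrt d+1)r_n)\le Ce_f(x,\ell_n).$$
Summing over $R$, we obtain
\begin{equation}\label{rec}
I(r)\le C\frac r{r_n}I(\ell_n)\qquad(\ell_{n+1}\le r\le r_n).
\end{equation}
In particular $I(\ell_{n+1})=O(\ell_{n+1}^{1-1/n})$. So, if $0<\theta'<\theta$, then $I(\ell_n)\le r_n^{\theta'}$ for large $n$. It follows that $I(r)=O(r^{\theta'})$, by monotonicity when $r_n\le r\le\ell_n$ and by \eqref{rec} when $\ell_{n+1}\le r\le r_n$.

Hence $\sum_{j\geq 2}2^{j\theta''}e_f(x,2^{-j})$ is $\mu$-integrable for every $\theta''<\theta$. By Lemma \ref{means}(b), $h_f\ge1+\theta$ at $\mu$-almost every point. In view of part (i), this also excludes $\dim E<s$.
\end{proof}

\section{The upper estimate}

In this section we prove Theorem \ref{th2}(i). Put $k=\lceil d/2\rceil$ and $m=d-k$, so that $1\le m\le k$. The vectors of $\R^k\times\{0\}$ are called \emph{horizontal}. We use the notation
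$$Q=(0,1)^d,\qquad B^*=B(0,\sqrt d+5),\qquad s_i=2^{-i}\quad(i\ge1).$$

\subsection{Construction of the set}

Given $\tau>0$, fix $0<a<1/3$ so small that $(a^{-4a}(1+2a))^m\le3^{\tau/2}$. We use finite stages of a classical singular doubling measure, of the type introduced by Kahane \cite{Ka}. Consider a random number in $[0,1)$ with independent ternary digits. The first $q$ digits take the values $0,1,2$ with probabilities $a,1-2a,a$, and the later ones are uniformly distributed. Let $\nu_q$ be its law, extended periodically to $\R$. Let $\mu_q$ be the product of the Lebesgue measure on $\R^k$ and $m$ copies of $\nu_q$.

The measure $\mu_q$ is absolutely continuous and invariant under horizontal translations, and $\mu_q(Q)=1$. The digits $0$ and $2$ have the same weight, so the $\nu_q$-masses of two adjacent triadic intervals of equal length have ratio at most $1/a$. Hence $\mu_q$ is doubling, with a constant depending only on $d$ and $a$. Moreover $\nu_q([0,3^{-j}])\le3^{-j}$ for all $j\geq 0$, and so
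\begin{equation}\label{layer}
\mu_q\{y\in Q:\dist(y,\partial Q)\le t\}\le6dt .
\end{equation}

Let $Y_q\subset(0,1)$ be the union of the open triadic intervals of length $3^{-q}$ for which at most $4aq$ of the first $q$ digits differ from $1$. Put $Z_q=(0,1)^k\times Y_q^m$. By the law of large numbers,
\begin{equation}\label{conc}
\mu_q(Z_q)\to1\qquad(q\to\infty).
\end{equation}
The number of intervals in $Y_q$ is $\sum_{j\le4aq}\binom qj2^j\le a^{-4aq}(1+2a)^q$. So $Z_q$ is covered by at most $3^{q(k+\tau/2)}$ cubes of side $3^{-q}$, and its Hausdorff content satisfies $\HH_\infty^{k+\tau}(Z_q)=O(3^{-q\tau/2})$.

Fix a countable dense subset $\mathcal O$ of the orthogonal group. Let $(\Phi_j)_{j\ge1}$ enumerate the similarities $y\mapsto c+\rho Oy$ with $c\in\mathbb Q^d$, $\rho>0$ rational and $O\in\mathcal O$. Choose $q_j$ such that $\HH_\infty^{k+\tau}(\Phi_j(Z_{q_j+l}))\le2^{-j}3^{-l\tau/2}$ for all $l\ge0$, and set
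$$G_l=\bigcup_{j\ge1}\ \bigcup_{q\ge q_j+l}\Phi_j(Z_q),\qquad N=\bigcap_{l\ge1}G_l .$$
The sets $G_l$ are open and $\HH_\infty^{k+\tau}(G_l)\to0$. Thus $N$ is a $G_\delta$ set and $\dim N\le k+\tau$.

\subsection{A self-improving estimate}

The first lemma is a version of \cite[Lemma 3.2]{PS}.

\begin{lemma}\label{segment}
For $0<t<1$ there is $\gamma(t)\in(0,1)$, depending only on $t$, $d$ and $a$, with the following property. Let $H:\R^d\to\R^d$ be $1$-Lipschitz, and suppose that
$$|y'-y|\le r,\qquad |v|\le r,\qquad |H(y'+v)-H(y')|>tr .$$
Then $\fint_{B(y,3r)}|DH|^2\,d\mu>\gamma(t)$ when $\mu$ is the Lebesgue measure. If $v$ is horizontal, the same holds for $\mu=\mu_q$, for every $q$.
\end{lemma}

\begin{proof}
On $B'=B(y',tr/4)$ we have $|H(\cdot+v)-H|\ge tr/2$. In both cases $\mu$ is absolutely continuous and invariant under translations parallel to $v$. Therefore
$$\frac{tr}2\mu(B')\le r\int_0^1\!\!\int_{B'}|DH(z+uv)|\,d\mu(z)\,du\le r\int_{B(y,3r)}|DH|\,d\mu .$$
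By doubling, $\mu(B')/\mu(B(y,3r))$ is bounded below in terms of $t$, $d$ and $a$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For a $1$-Lipschitz map $H:\R^d\to\R^d$, define the open sets
$$W_i=\Big\{y:\ \sup_{0<|v|\le1}\frac{|H(y+v)-H(y)|}{|v|}>\frac{s_i}2\Big\}.$$
In general $\mu_q(W_i\cap Q)$ cannot be bounded by $\int|DH|^2d\mu_q$ uniformly in $q$, because $\mu_q$ only detects horizontal increments. A one-sided differential inequality removes this difficulty.

\begin{lemma}\label{core}
There are positive numbers $C_2$, $(\kappa_i)_{i\ge1}$ and $(\alpha_n)_{n\ge0}$, depending only on $d$ and $a$, with the following property. Let $n\ge0$ and $0<\alpha\le\alpha_n$. Let $H:\R^d\to\R^d$ be $1$-Lipschitz, with
\begin{equation}\label{small}
\sup_{B^*}|H|\le\alpha^2,\qquad\int_{B^*}|DH|^2\,dy\le\alpha .
\end{equation}
Let $b_1,\dots,b_k\in\R^d$ have norms at most $6\sqrt d$, and put
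\begin{equation}\label{psi}
\Lambda=\sum_{j=1}^kb_j\cdot\partial_jH,\qquad \Psi=\Lambda+\frac12|DH|^2-\sum_{i=1}^n\kappa_i\one_{W_i}.
\end{equation}
If $\Psi\le2\alpha$ almost everywhere in $B^*$, then $\int_Q\Psi\,d\mu_q\ge-C_2\alpha$ for every $q$.
\end{lemma}

\begin{proof}
Put $g=|DH|^2\one_{B^*}$ and $t_i=\gamma(s_i/2)$. For $y\in Q$, let $\omega(y)$ be the supremum of $|H(y'+v)-H(y')|/r$ over all $0<r\le2$, all $y'$ with $|y'-y|\le r$, and all horizontal $v$ with $|v|\le r$.

\medskip
{\bf Step 1.} We show that, whatever the positive numbers $\kappa_i$ are, there is $C_1\ge1$ depending only on $d$ such that
\begin{equation}\label{self}
\MM g(y)\le C_1\Big(\alpha+\omega(y)+\MM g(y)\sum_{i=1}^n\frac{\kappa_i}{t_i}\Big)\qquad(y\in Q).
\end{equation}
For $r>1$ we have $\fint_{B(y,r)}g\le C\alpha$ by \eqref{small}. Let $r\le1$. Take a smooth function $0\le\phi\le1$, supported in $B(y,2r)$ and equal to $1$ on $B(y,r)$, with $|\nabla\phi|\le2/r$. Multiplying the inequality $\Psi\le2\alpha$ by $\phi$ and integrating, we get
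\begin{equation}\label{cacc}
\frac12\int_{B(y,r)}g\le2\alpha|B(y,2r)|+\Big|\int\phi\Lambda\Big|+\sum_{i=1}^n\kappa_i|W_i\cap B(y,2r)| .
\end{equation}

Let $\pi(y')$ be obtained from $y'$ by replacing its first $k$ coordinates with those of $y$. Then $H\circ\pi$ does not depend on the first $k$ variables, and $|H-H\circ\pi|\le2r\omega(y)$ on $B(y,2r)$. Hence
$$\Big|\int\phi\Lambda\Big|=\Big|\sum_{j=1}^k\int\partial_j\phi\ b_j\cdot(H-H\circ\pi)\Big|\le Cr^d\omega(y).$$
Since $B(y,5)\subset B^*$, Lemma \ref{segment} for the Lebesgue measure shows that $\MM g>t_i$ on $W_i\cap B(y,2)$. By \eqref{weakloc},
$$|W_i\cap B(y,2r)|\le Cr^d\MM g(y)/t_i .$$
Inserting these two bounds in \eqref{cacc} proves \eqref{self}.

\medskip
{\bf Step 2.} We now fix the constants:
$$t_i'=\frac{t_i}{4C_1},\qquad\kappa_i=2^{-i-1}\min\Big(\frac{t_i}{C_1},\frac{\gamma(t_i')}{C_0}\Big),\qquad\alpha_n=\min(1,t_1',\dots,t_n').$$
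As $g$ is bounded, the last term of \eqref{self} can be absorbed, and $\MM g\le2C_1(\alpha+\omega)$ on $Q$.

Let $i\le n$ and $y\in W_i\cap Q$. Then $\MM g(y)>t_i$, so $\omega(y)>2t_i'-\alpha\ge t_i'$. Thus there are $r,y',v$ as in the definition of $\omega(y)$ with
$$t_i'r<|H(y'+v)-H(y')|\le2\alpha^2 .$$
In particular $r\le2\alpha$. If $\dist(y,\partial Q)>6\alpha$, then $B(y,3r)\subset Q$, and Lemma \ref{segment} gives $\MM_{\mu_q}(g\one_Q)(y)>\gamma(t_i')$. By \eqref{layer} and \eqref{weak},
$$\mu_q(W_i\cap Q)\le36d\alpha+\frac{C_0}{\gamma(t_i')}\int_Qg\,d\mu_q .$$
By the choice of the $\kappa_i$, it follows that
$$\sum_{i=1}^n\kappa_i\,\mu_q(W_i\cap Q)\le36d\alpha+\frac12\int_Q|DH|^2\,d\mu_q .$$
Finally, integration along the lines parallel to the first $k$ axes and \eqref{small} give $|\int_Q\Lambda\,d\mu_q|\le C\alpha^2$. The lemma follows.
\end{proof}

\subsection{The variational argument}

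Let $f\in C^{1,1}(U)$ and let $B_0$ be a ball whose closure lies in $U$. Multiplying $f$ by a cut-off function equal to $1$ on $B_0$, we may assume that $f\in C^{1,1}(\R^d)$. Let $\Sigma$ be the diagonal matrix with $k$ entries $1$ and $m$ entries $-1$. Replacing $f$ by $\delta f+\frac12\Sigma x\cdot x$ with $\delta>0$ small, we may also assume that
\begin{equation}\label{saddle}
|D^2f-\Sigma|\le1/4 .
\end{equation}
These changes do not affect the points of $B_0$ where $F=\nabla f$ is differentiable. Note that $\Lip F\le2$.

Let $\mathcal D$ be a Borel set of full measure such that at each $x\in\mathcal D$ the derivative $M(x)=DF(x)$ exists and $\fint_{B(x,r)}|DF-M(x)|^2\to0$ as $r\to0$. For $x\in\mathcal D$, the matrix $M(x)$ is symmetric and $|M(x)-\Sigma|\le1/4$.

Suppose that we are given $n\ge0$, radii $r_1,\dots,r_n>0$, and symmetric matrices $M_1,\dots,M_n$ with $|M_i-\Sigma|\le1/4$. The functions
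$$S_i(x)=\sup_{0<|z|\le r_i}\frac{|F(x+z)-F(x)-M_iz|}{|z|}$$
are lower semicontinuous on $\R^d$. With the numbers $\kappa_i$ of Lemma \ref{core}, define a bounded function on $\mathcal D$ by
$$J_n(x)=|M(x)|^2-\sum_{i=1}^n\Big(2^{-i-1}|M(x)-M_i|^2+\kappa_i\one_{\{S_i\ge s_i\}}(x)\Big).$$
The key point is that the supremum of $J_n$ can be approached inside each $G_l$.

\begin{proposition}\label{sup}
Let $B$ be a ball and $\sigma=\sup_{\mathcal D\cap B}J_n$. Assume that there is $\ep>0$ such that every $x\in\mathcal D\cap B$ with $J_n(x)>\sigma-\ep$ satisfies
\begin{equation}\label{good}
S_i(x)<s_i\quad\text{and}\quad|M(x)-M_i|\le s_i/4\qquad(1\le i\le n).
\end{equation}
Then $\sup_{\mathcal D\cap B\cap G_l}J_n=\sigma$ for every $l$.
\end{proposition}

\begin{proof}
Let $0<\alpha\le\min(\ep,\alpha_n)$. Choose $x\in\mathcal D\cap B$ with $J_n(x)>\sigma-\alpha$, and write $M=M(x)$. Expanding the squares and using \eqref{good}, we find for $x'\in\mathcal D$
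\begin{multline}\label{expand}
J_n(x')-J_n(x)\ge\langle A,M(x')-M\rangle+\frac12|M(x')-M|^2\\
-\sum_{i=1}^n\kappa_i\one_{\{S_i\ge s_i\}}(x'),
\end{multline}
where $A=2M-\sum_{i=1}^n2^{-i}(M-M_i)$.

We have $|A/2-\Sigma|\le1/2$. Hence $|A|\le3\sqrt d$, and $A$ has $k$ positive and $m$ negative eigenvalues. Take pairwise orthogonal eigenvectors $v_1^\pm,\dots,v_m^\pm$ with $Av_j^\pm\cdot v_j^\pm=\pm1$; this is possible because $m\le k$. The bilinear form $A$ vanishes on the span of the $m$ vectors $v_j^++v_j^-$. So there is an orthogonal matrix $O_0$ such that the entries $a_{jl}$ of $A_0=O_0^TAO_0$ vanish when both $j>k$ and $l>k$. For a symmetric matrix $X$ with columns $X_j$, this gives
\begin{equation}\label{div}
\langle A_0,X\rangle=\sum_{j=1}^kb_j\cdot X_j,\qquad b_j=(a_{j1},\dots,a_{jk},2a_{j,k+1},\dots,2a_{jd}),
\end{equation}
and $|b_j|\le6\sqrt d$. Fix $O\in\mathcal O$ with $|O^TAO-A_0|\le\alpha$.

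For a small rational $\rho>0$, choose $c\in\mathbb Q^d$ with $|c-x|\le\rho$. Put $\Phi(y)=c+\rho Oy$, which is one of the maps $\Phi_j$, and
$$H(y)=\rho^{-1}O^T\big(F(\Phi(y))-F(x)-M(\Phi(y)-x)\big).$$
If $\Phi(y)\in\mathcal D$, then $DH(y)=O^T\big(DF(\Phi(y))-M\big)O$. This matrix is symmetric and has norm at most $1/2$, so $H$ is $1$-Lipschitz. Since $x\in\mathcal D$, as $\rho\to0$ we have $H\to0$ locally uniformly and $\int_{B^*}|DH|^2\to0$. So for small $\rho$ the conditions \eqref{small} hold and $\Phi(B^*)\subset B$.

We claim that for small $\rho$ and $1\le i\le n$,
\begin{equation}\label{transfer}
y\in B^*\setminus W_i\ \Longrightarrow\ S_i(\Phi(y))<s_i .
\end{equation}
By \eqref{good} there is $R\ge1$, independent of $\rho$, such that $S_i(x)+4(\sqrt d+6)/R<s_i$ for all $i\le n$. Let $y\in B^*\setminus W_i$, $x'=\Phi(y)$ and $0<|z|\le r_i$. Note that $|x'-x|\le(\sqrt d+6)\rho$. If $|z|\ge R\rho$, then
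$$\frac{|F(x'+z)-F(x')-M_iz|}{|z|}\le S_i(x)+\frac{4|x'-x|}{|z|}\le S_i(x)+\frac{4(\sqrt d+6)}R .$$
Otherwise $z=\rho Ov$ with $|v|<R$, and
$$\frac{|F(x'+z)-F(x')-M_iz|}{|z|}\le\frac{|H(y+v)-H(y)|}{|v|}+\frac{s_i}4\le\frac{3s_i}4 .$$
The last inequality holds for $|v|\le1$ because $y\notin W_i$, and for $1<|v|<R$ because $H\to0$ locally uniformly. This proves \eqref{transfer}, and we fix such a $\rho$.

Let $\Psi$ be given by \eqref{psi}. By the choice of $x$, and by \eqref{expand}, \eqref{div} and \eqref{transfer},
$$\alpha\ge J_n(\Phi(y))-J_n(x)\ge\Psi(y)-\alpha\qquad\text{for almost every }y\in B^* .$$
Thus Lemma \ref{core} applies, and for every $q$,
$$\int_QJ_n\circ\Phi\,d\mu_q\ge J_n(x)-\alpha-C_2\alpha\ge\sigma-(C_2+2)\alpha .$$
For large $q$ we have $\Phi(Z_q)\subset B\cap G_l$. Since $J_n$ is bounded, \eqref{conc} yields $\sup_{\mathcal D\cap B\cap G_l}J_n\ge\sigma-(C_2+2)\alpha$. It remains to let $\alpha\to0$.
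\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(i)]
Choose numbers $\ep_j>0$ such that
\begin{equation}\label{eps}
\sum_{j\ge i}\ep_j\le\min\big(\kappa_i,\,2^{-i-1}(s_i/4)^2\big)\qquad(i\ge1).
\end{equation}
We construct $x_n$, $M_n$, $r_n$ and nested balls $B_n$ by induction, so that the numbers $\sigma_n=\sup_{\mathcal D\cap B_n}J_n$ satisfy $\sigma_n>\sigma_{n-1}-\ep_n$ for $n\geq 1$.

Suppose that this has been done up to some index $n\ge0$. Let $x\in\mathcal D\cap B_n$ with $J_n(x)>\sigma_n-\ep_{n+1}$. For $1\le i\le n$,
\begin{align*}
2^{-i-1}|M(x)-M_i|^2+\kappa_i\one_{\{S_i\ge s_i\}}(x)&\le J_{i-1}(x)-J_n(x)\\
&<\sigma_{i-1}-\sigma_n+\ep_{n+1}\le\sum_{j=i}^{n+1}\ep_j .
\end{align*}
By \eqref{eps}, the point $x$ satisfies \eqref{good}. Proposition \ref{sup} therefore provides $x_{n+1}\in\mathcal D\cap B_n\cap G_{n+1}$ with $J_n(x_{n+1})>\sigma_n-\ep_{n+1}$. In particular
\begin{equation}\label{keep}
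S_i(x_{n+1})<s_i\qquad(1\le i\le n).
\end{equation}
Put $M_{n+1}=M(x_{n+1})$. As $F$ is differentiable at $x_{n+1}$, we can choose $r_{n+1}$ so that $S_{n+1}(x_{n+1})<s_{n+1}$. Let $B_{n+1}$ be a ball centered at $x_{n+1}$, of radius at most $2^{-n}$, whose closure lies in $B_n\cap G_{n+1}$. Then
$$\sigma_{n+1}\ge J_{n+1}(x_{n+1})=J_n(x_{n+1})>\sigma_n-\ep_{n+1},$$
which completes the induction.

The points $x_n$ converge to a point $x_\infty\in B_0\cap N$. By \eqref{keep} and lower semicontinuity, $S_i(x_\infty)\le s_i$ for every $i$. Hence $\|M_i-M_j\|\le s_i+s_j$, and the matrices $M_i$ converge to some $M_\infty$ with
$$|F(x_\infty+z)-F(x_\infty)-M_\infty z|\le2s_i|z|\qquad(|z|\le r_i).$$
So $F=\nabla f$ is differentiable at $x_\infty$.
\end{proof}

\section{The lower estimate}

The number $k=\lceil d/2\rceil$ now appears for the complementary reason. Since $k\le d+1-k$, every symmetric matrix $M$ satisfies $\lambda_k(-M)=-\lambda_{d+1-k}(M)\le-\lambda_k(M)$, and so
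\begin{equation}\label{half}
\lambda_k(M)\le0\quad\text{or}\quad\lambda_k(-M)\le0 .
\end{equation}
There is thus always a $k$-plane along which a bounded Hessian has room to move.

\begin{lemma}\label{step}
Let $\HH^k(E)=0$ and $L\ge2$. Let $u\in C^{1,1}(\R^d)$ satisfy $\|D^2u\|\le L$ and be smooth on an open set $\Omega\supset E$. Let $0<\delta\le1/(4d)$ and let $\ep:\Omega\to(0,\infty)$ be continuous. Then there is $w\in C^{1,1}(\R^d)$, smooth on a neighborhood of $E$, such that $|w|\le\ep$ in $\Omega$, $w=0$ outside $\Omega$, $\|D^2(u+w)\|\le L+2\delta$, and
$$\Delta w(x)\ge1/4\qquad\text{whenever }x\in E\text{ and }\lambda_k(D^2u(x))\le1/2 .$$
\end{lemma}

\begin{proof}
Take a partition of unity $(\zeta_j)$ on $\Omega$ and values $X_j$ of $D^2u$ such that $\|D^2u-X_j\|\le\delta$ on $\supp\zeta_j$. If $\lambda_k(X_j)\le1$, let $\Pi_j$ be the projection onto the span of $k$ orthonormal eigenvectors for $\lambda_1(X_j),\dots,\lambda_k(X_j)$. Otherwise let $\Pi_j=0$. Let $w$ be given by Proposition \ref{pert}.

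Since $L\ge2$, we have $-LI\le X_j+T_j\le X_j+\Pi_j\le LI$. In $\Omega$, the matrix $D^2(u+w)$ is within $2\delta$ of the convex combination $\sum_j\zeta_j(X_j+T_j)$, and outside $\Omega$ it equals $D^2u$. This gives the bound on the Hessian. If $\lambda_k(D^2u(x))\le1/2$ and $\zeta_j(x)>0$, then $\lambda_k(X_j)\le1$. So the last assertion follows from Proposition \ref{pert}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Put $\delta_n=2^{-n}/(4d)$ and $L_n=2+2\sum_{j<n}\delta_j\le3$. We construct functions $f_n\in C^{1,1}(\R^d)$ with $\|D^2f_n\|\le L_n$, and decreasing open sets $\Omega_n\supset E$ such that $f_n$ is smooth on $\Omega_n$. Start with $f_1=0$ and $\Omega_1=\R^d$.

Given $f_n$ and $\Omega_n$, and $x\in\Omega_n$, let $2\rho_n(x)$ be the supremum of the radii $r\le1/n$ such that $B(x,r)\subset\Omega_n$ and the set $D^2f_n(B(x,r))$ has diameter at most $1/n$. The function $\rho_n$ is positive and $1$-Lipschitz on $\Omega_n$. Apply Lemma \ref{step} to $u=(-1)^nf_n$ on $\Omega_n$, with $L=L_n$, $\delta=\delta_n$ and $\ep=2^{-n}\min_{j\le n}\rho_j^2$. Call the resulting function $w_n$ and put $f_{n+1}=f_n+(-1)^nw_n$. Let $\Omega_{n+1}\subset\Omega_n$ be an open neighborhood of $E$ on which $w_n$ is smooth.

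The functions $f_n$ converge uniformly to some $f\in C^{1,1}(\R^d)$ with $\|D^2f\|\le3$, and $|f-f_n|\le2^{1-n}\rho_n^2$ on $\Omega_n$. Let $x\in E$ and $r=\rho_n(x)$. On the closed ball of center $x$ and radius $r$ we have $|f-f_n|\le2^{3-n}r^2$. Hence, for every unit vector $v$,
$$\Big|\frac{f(x+rv)+f(x-rv)-2f(x)}{r^2}-D^2f_n(x)v\cdot v\Big|\le\frac1n+2^{5-n}.$$

Suppose that $f$ is twice differentiable at $x$. The last inequality shows that $D^2f_n(x)$ converges to some matrix $M$. By \eqref{half}, we have $\lambda_k((-1)^nD^2f_n(x))\le1/2$ either for all large even $n$ or for all large odd $n$. For these $n$, Lemma \ref{step} gives $|\Delta f_{n+1}(x)-\Delta f_n(x)|\ge1/4$, which contradicts the convergence. So the convex $C^{1,1}$ function $f+\frac32|x|^2$ is twice differentiable at no point of $E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G.~Alberti, M.~Cs\"ornyei and D.~Preiss.
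Differentiability of Lipschitz functions, structure of null sets, and other problems.
{\em Proceedings of the ICM 2010}, Vol.~III, 1379--1394.

\bibitem{Al} A.~D.~Alexandrov.
Almost everywhere existence of the second differential of a convex function and some properties of convex surfaces connected with it.
{\em Leningrad State Univ. Ann. Math. Ser.}, 6:3--35, 1939.

\bibitem{BP} J.~M.~Borwein and D.~Preiss.
A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions.
{\em Trans. Amer. Math. Soc.}, 303:517--527, 1987.

\bibitem{Br} Y.~Brenier.
Polar factorization and monotone rearrangement of vector-valued functions.
{\em Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{BS} Z.~Buczolich and S.~Seuret.
Multifractal properties of typical convex functions.
arXiv:1704.02816, 2017.

\bibitem{DPR} G.~De Philippis and F.~Rindler.
On the structure of $\mathcal A$-free measures and applications.
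{\em Ann. of Math.}, 184:1017--1039, 2016.

\bibitem{DM} M.~Dor\'e and O.~Maleva.
A compact universal differentiability set with Hausdorff dimension one.
{\em Israel J. Math.}, 191:889--900, 2012.

\bibitem{Ga} A.~G\'asp\'ar.
Solution of Laczkovich's Lipschitz mapping problem.
arXiv:2610.38834, 2026.

\bibitem{Ka} J.-P.~Kahane.
Trois notes sur les ensembles parfaits lin\'eaires.
{\em Enseign. Math.}, 15:185--192, 1969.

\bibitem{LL} J.-M.~Lasry and P.-L.~Lions.
A remark on regularization in Hilbert spaces.
{\em Israel J. Math.}, 55:257--266, 1986.

\bibitem{LPT} J.~Lindenstrauss, D.~Preiss and J.~Ti\v ser.
{\em Fr\'echet Differentiability of Lipschitz Functions and Porous Sets in Banach Spaces}.
Princeton University Press, 2012.

\bibitem{Ma} P.~Mattila.
{\em Geometry of Sets and Measures in Euclidean Spaces}.
Cambridge University Press, 1995.

\bibitem{Mc1} R.~J.~McCann.
Existence and uniqueness of monotone measure-preserving maps.
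{\em Duke Math. J.}, 80:309--323, 1995.

\bibitem{Mc2} R.~J.~McCann.
A convexity principle for interacting gases.
{\em Adv. Math.}, 128:153--179, 1997.

\bibitem{Mo} J.-J.~Moreau.
Proximit\'e et dualit\'e dans un espace hilbertien.
{\em Bull. Soc. Math. France}, 93:273--299, 1965.

\bibitem{Pr} D.~Preiss.
Differentiability of Lipschitz functions on Banach spaces.
{\em J. Funct. Anal.}, 91:312--345, 1990.

\bibitem{PS} D.~Preiss and G.~Speight.
Differentiability of Lipschitz functions in Lebesgue null sets.
{\em Invent. Math.}, 199:517--559, 2015. arXiv:1304.6916.

\bibitem{Zah} Z.~Zahorski.
Sur l'ensemble des points de non-d\'erivabilit\'e d'une fonction continue.
{\em Bull. Soc. Math. France}, 74:147--178, 1946.

\bibitem{Zaj} L.~Zaj\'\i\v cek.
On the differentiation of convex functions in finite and infinite dimensional spaces.
{\em Czechoslovak Math. J.}, 29:340--348, 1979.

\end{thebibliography}

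\end{document}
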